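\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}
\title[Semialgebraic $C^m$ extensions and sections]{Semialgebraic $C^m$ Extensions and Sections in Arbitrary Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Semialgebraic $C^m$ solutions of semialgebraic extension problems, linear equations and convex selection problems in $\R^n$ are constructed for all $m,n\geq1$, assuming only that some $C^m$ solution exists. This answers a question of Bierstone and Milman, and its generalization to bundles of jets by Fefferman and Luli. The solutions are assembled recursively from solutions on the faces of concentric cubes. An inverse inequality for definable families controls the derivatives across the faces, and a bounded number of centers is shown to suffice. The norm estimate and the complexity are uniform in parameters, and the results hold in every o-minimal expansion of the real field.
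\end{abstract}
\maketitle

\section{Introduction}

Fefferman and Luli proved in \cite{FL22} that a semialgebraic bundle of $m$-jets over $\R^2$ has a semialgebraic $C^m$ section whenever it has a $C^m$ section, and they asked whether the same is true over $\R^n$. Their problem contains two older ones. The first is a question of Bierstone and Milman (see \cite{AT19,FL22}): if a semialgebraic function on $E\subset\R^n$ has a $C^m$ extension to $\R^n$, does it have a semialgebraic $C^m$ extension? The second is the same question for the solutions of a linear system $A(x)u(x)=f(x)$ with semialgebraic data. The existence of $C^m$ solutions is characterized in \cite{Fef06,FL14}. The solutions obtained there involve partitions of unity with infinitely many terms, and need not be semialgebraic.

In higher dimensions, Fefferman and Koll\'ar \cite{FK13} treated equations with $m=0$, and Aschenbrenner and Thamrongthanyalak \cite{AT19} treated extensions with $m=1$. Parusi\'nski and Rainer \cite{PR} obtained definable $C^{1,\omega}$ extensions and definable Lipschitz selections of maps with affine values. Bierstone, Campesato and Milman \cite{BCM21} allowed all $m$ and $n$, with a loss of derivatives: a $C^r$ solution, for a suitable $r=r(m)$, yields a semialgebraic $C^m$ solution. When the whole $m$-jet is prescribed on a closed set, the extension theorem of Kurdyka and Paw\l ucki \cite{KP14} applies. To our knowledge, the question of Bierstone and Milman has remained open for all $n\geq3$ and $m\geq2$.

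We answer these questions affirmatively for all $m$ and $n$, with no loss of derivatives. We consider maps $u\in C^m(\R^n;\R^D)$ subject to
\begin{equation}\label{eq:problem}
J_xu\in H(x),\qquad u(x)\in K(x)\qquad\forall~x\in\R^n,
\end{equation}
where $J_xu$ is the $m$-jet, $H(x)$ is a coset of a module of jets, and $K(x)$ is convex. Let $H$ and $K$ be semialgebraic, or more generally definable in an o-minimal structure on the real field. Theorem~\ref{thm:main} states that if \eqref{eq:problem} has a solution $u$, then it has a definable solution $v$ with
\[
\sup|v|\leq\sup|u|,\qquad \sup|\nabla^mv|\leq C\sup|\nabla^mu|.
\]
If $(H,K)$ ranges over a definable family, then $C$ is uniform and $v$ can be taken from a single definable family.

The construction shares its recursive structure with the $H^m$-conforming virtual elements of Chen, Huang and Wei \cite{CHW}. They define a function on a polytope by posing a problem of the same kind on its faces, recursively in the dimension. In their lowest degree case, the only remaining data are jets at finitely many vertices, and an inverse inequality is carried through the recursion. They fill the interior of the polytope by solving a polyharmonic equation, which would destroy semialgebraicity. We instead sweep $\R^n\setminus\{c\}$ by the faces of all cubes centered at $c$, so that no interior is left to fill. These faces form $2n$ pyramids with vertex $c$. On the first pyramid the solution has the form
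\[
v\big(c+(t,ty)\big)=(J_cu)(t,ty)+t^mw(t,y),
\]
where $w(t,\cdot)$ solves a problem of type \eqref{eq:problem} in $\R^{n-1}$. No theorem of \cite{CHW} is needed.

Although the solutions on different faces are chosen separately, definability forces the inverse inequality
\[
\|\partial_t^jw(t,\cdot)\|_{C^{m-j}}\lesssim t^{-j}\sup_{|s-t|\leq t/2}\|w(s,\cdot)\|_{C^m}
\]
outside a bounded number of dyadic ranges of $t$. Its proof differentiates along a curve of maximizers. This device comes from the Yomdin--Gromov parametrization \cite{Gro87}, in the form used by Pila and Wilkie \cite{PW06}. Related estimates appear in \cite{KP14}, and the planar argument of \cite{FL22} also works with parallel segments near a point. The step that closes our induction is Lemma~\ref{lem:vertices}. It shows that the exceptional ranges can be covered by repeating the construction at a bounded number of further vertices.

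The main theorem is then applied to extensions, including nonnegative ones, and to linear equations and inequalities. We also deduce that definable sections of a bundle are dense among its $C^m$ sections, and that the existence theorem holds for $C^{m-1,1}$ selections of closed convex sets, in particular for Lipschitz selections.

Section~\ref{sec:pre} fixes the notation and lists the facts on definable sets that we use. Section~\ref{sec:inverse} treats traces of bundles on hyperplanes and the inverse inequality. The recursive construction is carried out in Section~\ref{sec:construction}, and the applications follow in Section~\ref{sec:appl}.

\section{Preliminaries}\label{sec:pre}

\subsection{Notation}
Integers $m,D\geq1$ are fixed. For a vector $x$ we write $|x|$ for the maximum norm, and we set $Q(c,r):=\{x:|x-c|\leq r\}$. Diameters refer to this norm. Membership in $C^m$ implies no boundedness. For a map $u$ on $\R^n$ put
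\[
|u|_j:=\max_{|\alpha|=j}\sup_{\R^n}|\partial^\alpha u|\in[0,\infty],\qquad \|u\|_\ell:=\max_{j\leq\ell}|u|_j,
\]
where $|\alpha|$ is the length of the multi-index. Taylor's formula on unit cubes gives
\begin{equation}\label{eq:interp}
\|u\|_m\leq C(m,n)\,(|u|_0+|u|_m).
\end{equation}
The space $\R^0$ is a point, on which $|u|_j:=0$ for $j\geq1$.

Let $\mathcal R$ be the ring of polynomials in $\xi=(\xi_1,\dots,\xi_n)$ of degree at most $m$, with products truncated at degree $m$. Let $\mathcal P:=\mathcal R^D$, regarded as an $\mathcal R$-module and equipped with a Euclidean norm. The jet of $u$ at $x$ is
\[
(J_xu)(\xi):=\sum_{|\alpha|\leq m}\frac{\partial^\alpha u(x)}{\alpha!}\,\xi^\alpha .
\]

\subsection{Definability conditions}
We fix an o-minimal expansion of the real field, and ``definable'' allows real parameters. The reader may replace this word by ``semialgebraic'' throughout. A \emph{definable family} of sets or maps consists of the fibers of one definable set or map over a definable parameter set. Members of a family of maps need not be continuous. We use the following standard facts; see \cite[Chapters 3, 6 and 7]{vdD98}.
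\begin{itemize}
\item[(D1)] Sets described by first-order formulas in definable data are definable. This covers limits, suprema, derivatives, and the property of being $C^m$. From a definable family of nonempty sets one can choose elements definably.
\item[(D2)] For each finite $p$, finitely many definable sets and functions admit a compatible cylindrical decomposition into $C^p$ cells, on each of which the functions are $C^p$.
\item[(D3)] The cardinalities in a definable family of finite sets are bounded.
\item[(D4)] If $g(t,y)$ is definable, $t$ ranges over an interval, and every $g(t,\cdot)$ is continuous, then $g$ is jointly continuous once finitely many values of $t$ are removed.
\end{itemize}
Fact (D4) is in \cite[Chapter 6, \S2]{vdD98}; one may first replace $g$ by the bounded function $g/(1+|g|)$.

By (D2), an infinite definable subset of $\R$ contains an interval, and a definable function of one variable has one-sided limits in $[-\infty,\infty]$. Moreover, suppose a definable subset of $\R^2$ contains a segment $\{t\}\times(0,s(t))$, with $s(t)>0$, for every $t$ in an interval. Then it contains a rectangle $I\times(0,s_0)$, on which finitely many given definable functions may be assumed $C^1$.

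\subsection{Constraint systems}
A \emph{bundle} $H$ assigns to each $x\in\R^n$ a set $H(x)\subset\mathcal P$ that is empty or a coset of an $\mathcal R$-submodule $I(x)$. Equivalently,
\begin{equation}\label{eq:coset}
P_0+q(P_1-P_2)\in H(x)\qquad\forall~P_0,P_1,P_2\in H(x),\ q\in\mathcal R.
\end{equation}
We put $I(x):=\{0\}$ if $H(x)$ is empty. A \emph{section} of $H$ is a map $u\in C^m(\R^n;\R^D)$ with $J_xu\in H(x)$ for all $x$.

A \emph{constraint system} is a pair $\Gamma=(H,K)$, where $H$ is a bundle and each $K(x)\subset\R^D$ is convex. No closedness or continuity is assumed. A map $v$ \emph{solves $\Gamma$ at $x$} if it is $C^m$ near $x$, $J_xv\in H(x)$, and $v(x)\in K(x)$. A \emph{solution} is a map that solves $\Gamma$ at every point.

\begin{lemma}\label{lem:pou}
Let $\theta_1,\dots,\theta_L$ be nonnegative and $C^m$ near $x$, with sum $1$ near $x$. If $v_l$ solves $\Gamma$ at $x$ whenever $x\in\supp\theta_l$, then $\sum_l\theta_lv_l$ solves $\Gamma$ at $x$.
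\end{lemma}
\begin{proof}
Terms with $x\notin\supp\theta_l$ vanish near $x$, so we discard them and renumber. The value of the sum at $x$ is a convex combination of points of $K(x)$. Its jet is $J_xv_1+\sum_lJ_x\theta_l\,(J_xv_l-J_xv_1)$, which lies in $H(x)$.
\end{proof}

We will prove the following statement by induction on $n$.
\begin{itemize}
\item[$(\mathrm S_n)$] For every definable family $(\Gamma_a)_{a\in A}$ of constraint systems on $\R^n$ there are a definable family $\mathcal F$ of maps and a constant $C$ with this property: for every $a\in A$ and every solution $u$ of $\Gamma_a$, there is a solution $v\in\mathcal F$ of $\Gamma_a$ such that
\begin{equation}\label{eq:bounds}
|v|_0\leq|u|_0,\qquad |v|_m\leq C|u|_m.
\end{equation}
\end{itemize}
The solution $u$ is not assumed definable. An inequality whose right-hand side involves an infinite norm is regarded as void. By \eqref{eq:interp}, the bounds \eqref{eq:bounds} imply $\|v\|_m\leq C'\|u\|_m$. Statement $(\mathrm S_0)$ holds with $\mathcal F=\R^D$ and $v=u$.

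The constants hidden in $\lesssim$ may depend on $m$, $n$, $D$ and the definable families under consideration. They never depend on the member of a family or on $u$.

\section{Traces and inverse inequality}\label{sec:inverse}

A function assembled from its restrictions to parallel hyperplanes must satisfy the constraints on its full jet, and it must be smooth in the transverse direction. In this section we show that both requirements can fail only on boundedly many hyperplanes.

\subsection{Traces of bundles}
This subsection is needed only for constraints on derivatives. Let $\pi$ denote truncation at degree $m-1$. For $h\in\R^n$ and $P\in\mathcal P$ put
\[
\partial_hP:=\sum_ih_i\frac{\partial P}{\partial\xi_i},\qquad \tau_hP:=\pi P+\partial_hP .
\]
If $g$ is $C^m$ near $x$, then
\begin{equation}\label{eq:holonomic}
\pi J_{x+h}g=\tau_hJ_xg+o(|h|).
\end{equation}
This suggests a first-order variant of the Glaeser refinement used in \cite{Fef06,FL14}:
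\[
H'(x):=\big\{P\in H(x):\ \dist\big(\tau_hP,\pi H(x+h)\big)=o(|h|)\text{ as }h\to0\big\}.
\]

\begin{lemma}\label{lem:refine}
The refinement $H'$ is a bundle with the same sections as $H$. Its submodules $I'(x)\subset I(x)$ satisfy
\begin{equation}\label{eq:Iprime}
\dist\big(\tau_hS,\pi I(x+h)\big)=o(|h|)\qquad\forall~S\in I'(x).
\end{equation}
The refinements of a definable family of bundles form a definable family.
\end{lemma}
\begin{proof}
Let $P_0,P_1,P_2\in H'(x)$ and $q\in\mathcal R$. Choose $P_i^h\in H(x+h)$ with $\pi P_i^h=\tau_hP_i+o(|h|)$. The product rule gives
\[
\tau_h(qS)=\pi\big((q+\partial_hq)\,\tau_hS\big)+O(|h|^2)\qquad\forall~S\in\mathcal P.
\]
Hence $P_0^h+(q+\partial_hq)(P_1^h-P_2^h)$, which belongs to $H(x+h)$, has truncation $\tau_h(P_0+q(P_1-P_2))+o(|h|)$. This proves \eqref{eq:coset} for $H'$. Sections are preserved by \eqref{eq:holonomic}. Writing a nonzero $S\in I'(x)$ as a difference of two elements of $H'(x)$ gives \eqref{eq:Iprime}. Definability follows from (D1).
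\end{proof}

Set $H^{(0)}:=H$ and $H^{(k+1)}:=(H^{(k)})'$, with submodules $I^{(k)}$. The condition $J_xv\in H^{(m)}(x)+\xi_1\mathcal P$ involves only the restriction of $v$ to the hyperplane through $x$ on which the first coordinate is constant.

\begin{lemma}\label{lem:trace}
Let $(H_a)$ be a definable family of bundles on $\R^n$. There are finite sets $T_a\subset\R$ of bounded cardinality with the following property. Suppose that $H_a$ has a section, that $O\subset\{x:x_1\notin T_a\}$ is open, and that $v\in C^m(O;\R^D)$ satisfies
\[
J_xv\in H_a^{(m)}(x)+\xi_1\mathcal P\qquad\forall~x\in O.
\]
Then $J_xv\in H_a(x)$ for all $x\in O$.
\end{lemma}
\begin{proof}
For $k=1,\dots,m$ define the linear spaces
\[
\Lambda_{a,k}(x):=\pi\big(I_a^{(m-k)}(x)+\xi_1^k\mathcal P\big).
\]
Take a $C^1$ cell decomposition in the variables $(a,x_1,\dots,x_n)$, in this order, such that the orthogonal projectors onto these spaces are continuous on each cell. For fixed $a$ it induces decompositions of $\R^n$ and of the $x_1$-axis. Let $T_a$ consist of the one-point cells of the latter. We now drop $a$ from the notation.

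If $x_1\notin T$, the cell containing $x$ contains a $C^1$ curve $\gamma$ with $\gamma(0)=x$ and $\gamma_1(s)=x_1+s$. Indeed, its coordinates can be defined successively. On a graph we follow the graph. In a band with two finite boundaries we keep the relative position between them. In an unbounded band we keep the distance to the finite boundary, or keep the coordinate constant if there is none.

Let $u$ be a section of $H$, hence of all $H^{(k)}$, and put $g:=v-u$. We claim that
\begin{equation}\label{eq:tracek}
J_xg\in I^{(m+1-k)}(x)+\xi_1^k\mathcal P\qquad\forall~x\in O
\end{equation}
for $k=1,\dots,m+1$. The case $k=1$ is the hypothesis, and the case $k=m+1$ is the conclusion.

Assume \eqref{eq:tracek} for some $k\leq m$, and fix $x\in O$. Write
\[
J_xg=S+R,\qquad S\in I^{(m+1-k)}(x),\qquad R=\xi_1^kG,\qquad \deg G\leq m-k.
\]
Let $\gamma$ be as above, $\eta:=\gamma'(0)$, and $h:=\gamma(s)-x=s\eta+o(s)$. By \eqref{eq:tracek} at $x+h$, we have $\pi J_{x+h}g\in\Lambda_k(x+h)$. Thus \eqref{eq:holonomic} and \eqref{eq:Iprime} give
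\[
\dist\big(\tau_hR,\Lambda_k(x+h)\big)=o(|s|).
\]
Since $\pi R\in\Lambda_k(x+h)$, we may replace $\tau_hR$ by $\partial_hR$. Dividing by $s$ and using the continuity of the projector along $\gamma$, we obtain $\partial_\eta R\in\Lambda_k(x)$.

In $\mathcal P$ we have $\xi_1\pi P=\xi_1P$ for every $P$. Therefore
\[
\xi_1\partial_\eta R\in I^{(m-k)}(x)+\xi_1^{k+1}\mathcal P .
\]
Because $\eta_1=1$, the left-hand side equals $kR+\xi_1^{k+1}\partial_\eta G$. Hence $R$ lies in the space on the right, and so does $S$. This is \eqref{eq:tracek} for $k+1$.
\end{proof}

\subsection{Inverse inequality}
We first treat regularity in the transverse variable, and then estimate the derivatives.

\begin{lemma}\label{lem:C1}
Let $g:(0,\infty)\times\R^d\to\R$ be definable, with $g(t,\cdot)\in C^1$ for every $t$. Then $g$ is $C^1$ on $((0,\infty)\setminus T)\times\R^d$ for some finite set $T$.
\end{lemma}
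\begin{proof}
By (D4), after removing finitely many $t$ we may assume that $g$ and $\nabla_yg$ are continuous. Suppose that $y(\cdot)$ and $\phi(\cdot):=g(\cdot,y(\cdot))$ are differentiable at $t$. We have
\[
g(t+h,y(t))-g(t,y(t))=\phi(t+h)-\phi(t)-\big[g(t+h,y(t+h))-g(t+h,y(t))\big].
\]
The mean value theorem in $y$ then shows that $\partial_tg$ exists at $(t,y(t))$, with
\begin{equation}\label{eq:chain}
\partial_tg(t,y(t))=\phi'(t)-\nabla_yg(t,y(t))\cdot y'(t).
\end{equation}

Suppose that for infinitely many $t$ there is a point $y(t)$ at which $\partial_tg$ does not exist. By (D1) and (D2), we can choose $y(\cdot)$ on an interval so that $y$ and $\phi$ are $C^1$. This contradicts \eqref{eq:chain}. So, after removing finitely many more $t$, the derivative $\partial_tg$ exists everywhere.

Suppose next that $\partial_tg(t,\cdot)$ is discontinuous for all $t$ in an interval. By (D1) there are definable $y(t)$, $e(t)>0$ and $z(t,s)$, $0<s<1$, such that
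\begin{equation}\label{eq:jump}
|z(t,s)-y(t)|<s,\qquad |\partial_tg(t,z(t,s))-\partial_tg(t,y(t))|\geq e(t).
\end{equation}
Let $\psi(t,s)$ be either a component of $z(t,s)-y(t)$ or the function $g(t,z(t,s))-g(t,y(t))$. In each case $\psi(t,s)\to0$ as $s\to0$. By (D2), we may assume that $y$ and $\phi$ are $C^1$ on an interval $I$, and that all these functions $\psi$ are $C^1$ on $I\times(0,s_0)$.

The limit of $\partial_t\psi(t,s)$ as $s\to0$ exists in $[-\infty,\infty]$. We claim that it vanishes for all but finitely many $t\in I$. Otherwise, after a change of sign, it exceeds some $\delta>0$ on an interval. Then $\partial_t\psi>\delta$ on a rectangle $[t_1,t_2]\times(0,s_1)$ with $t_1<t_2$. It follows that $\psi(t_2,s)-\psi(t_1,s)\geq\delta(t_2-t_1)$, which is impossible as $s\to0$.

Now apply \eqref{eq:chain} to the curves $z(\cdot,s)$ and $y(\cdot)$. The claim gives $\partial_tg(t,z(t,s))\to\partial_tg(t,y(t))$ for all but finitely many $t\in I$, contrary to \eqref{eq:jump}. Thus $\partial_tg(t,\cdot)$ is continuous for all but finitely many $t$. A further use of (D4) completes the proof.
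\end{proof}

\begin{lemma}[Inverse inequality]\label{lem:inverse}
Let $\ell,d\geq0$, and let $(w_b)$ be a definable family of maps $(0,\infty)\times\R^d\to\R^D$. Assume that each $w_b(t,\cdot)$ is $C^\ell$ and vanishes for $|y|\geq4$. Then there is a definable family of finite sets $T_b\subset(0,\infty)$ such that $w_b$ is $C^\ell$ on $((0,\infty)\setminus T_b)\times\R^d$, and
\begin{equation}\label{eq:inverse}
\|\partial_t^jw_b(t,\cdot)\|_{\ell-j}\leq C(\ell,d)\,\rho^{-j}\sup_{|s-t|\leq\rho}\|w_b(s,\cdot)\|_\ell,\qquad 0\leq j\leq\ell,
\end{equation}
whenever $\rho>0$ and $[t-\rho,t+\rho]\subset(0,\infty)\setminus T_b$.
\end{lemma}
\begin{proof}
We argue componentwise and by induction on $\ell$. For $\ell=0$, let $T_b$ be the projection to the $t$-axis of the set of discontinuities of $w_b$. It is definable in $b$, and finite by (D4).

Let $\ell\geq1$, and put $g:=\partial_y^\beta w_b$ with $|\beta|\leq\ell-1$. The values of $t$ for which $g$ fails to be $C^1$ near some point $(t,y)$ form a finite set, by Lemma~\ref{lem:C1}, and this set is definable in $b$. Put these values in $T_b$, for all such $\beta$.

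For the remaining $t$, choose a maximizer $y(t)$ of $|\partial_tg(t,\cdot)|$ on $Q(0,4)$, definably in $(b,t)$, and set $\phi(t):=g(t,y(t))$. By (D2) we can enlarge $T_b$ so that, on each complementary interval, each of the functions $\phi,y_1,\dots,y_d$ is $C^2$ and is convex or concave. The derivative of such a function at $t$ lies between its difference quotients on $[t-\rho,t]$ and $[t,t+\rho]$. Consequently
\[
|y_i'(t)|\leq\frac8\rho,\qquad |\phi'(t)|\leq\frac2\rho\sup_{|s-t|\leq\rho}|g(s,\cdot)|_0 .
\]
Inserting these bounds in \eqref{eq:chain} yields
\begin{equation}\label{eq:inverse1}
\sup_y|\partial_t\partial_y^\beta w_b(t,y)|\leq\frac{2+8d}{\rho}\sup_{|s-t|\leq\rho}\|w_b(s,\cdot)\|_\ell .
\end{equation}

For $t\notin T_b$, Schwarz's theorem shows that $\partial_tw_b(t,\cdot)$ is $C^{\ell-1}$, with $\partial_y^\beta\partial_tw_b=\partial_t\partial_y^\beta w_b$. Define $\partial_tw_b$ to be zero for $t\in T_b$. Apply the induction hypothesis to $\partial_tw_b$ and to each $\partial_{y_i}w_b$, and enlarge $T_b$ accordingly. All first derivatives of $w_b$ are then $C^{\ell-1}$ for $t\notin T_b$, so $w_b$ is $C^\ell$ there. For $j\geq1$, estimate \eqref{eq:inverse} follows by combining the estimate for $\partial_tw_b$ with \eqref{eq:inverse1}, both with radius $\rho/2$. For $j=0$ it is trivial.
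\end{proof}

\section{Definable solutions in arbitrary dimension}\label{sec:construction}

Let $n\geq1$, assume $(\mathrm S_{n-1})$, and fix a definable family $\Gamma_a=(H_a,K_a)$, $a\in A$, of constraint systems on $\R^n$. We first construct solutions around one vertex, and then combine boundedly many vertices.

\subsection{Gluing solutions on faces}
For $j\in\mathbb Z$ and $c\in\R^n$ define
\[
r_j:=2^{-j},\qquad \Sigma_j(c):=\{x:r_{j+1}<|x-c|\leq r_j\}.
\]

\begin{lemma}\label{lem:faces}
There are a definable family $\mathcal G$ of maps $\R^n\to\R^D$ and an integer $N$ with the following property. Let $u$ be a solution of $\Gamma_a$ with $M:=|u|_m\in(0,\infty]$, and let $c\in\R^n$. Then there are $v_c\in\mathcal G$ and $Z_c\subset\mathbb Z$, with $\#Z_c\leq N$, such that $v_c$ solves $\Gamma_a$ at every point of
\[
\Omega_c:=\R^n\setminus\bigcup_{j\in Z_c}\Sigma_j(c),
\]
and
\begin{equation}\label{eq:vc}
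|\partial^\alpha(v_c-u)(x)|\lesssim M|x-c|^{m-|\alpha|}\qquad\forall~x\in\Omega_c,\ |\alpha|\leq m.
\end{equation}
\end{lemma}
\begin{proof}
\emph{Step 1: the problems on the faces.}
Let $b=(a,c,P,\varepsilon)$ range over $A\times\R^n\times\mathcal P\times(0,\infty)$, and put $p(x):=P(x-c)$. In the half-space $x_1>c_1$ use the coordinates
\[
x=c+(t,ty),\qquad t>0,\quad y\in\R^{n-1}.
\]
For fixed $b$ and $t$, consider the following conditions on $w\in C^m(\R^{n-1};\R^D)$, in which $\xi'=(\xi_2,\dots,\xi_n)$:
\begin{equation}\label{eq:face}
\begin{aligned}
&J_yw\in\big\{t^{-m}(S-J_xp)(0,t\xi'):S\in H_a^{(m)}(x)\big\} &&\text{if }|y|\leq3,\\
&w(y)\in t^{-m}\big(K_a(x)-p(x)\big) &&\text{if }|y|\leq3,\\
&w(y)=0 &&\text{if }|y|\geq4.
\end{aligned}
\end{equation}
Substituting $(0,t\xi')$ for $\xi$ is a surjective homomorphism of jet rings, so it carries cosets of submodules to cosets of submodules. Hence \eqref{eq:face} is a definable family of constraint systems on $\R^{n-1}$, with parameters $(b,t)$. Let $\mathcal F'$ be the family that $(\mathrm S_{n-1})$ provides for it.

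If \eqref{eq:face} has a solution in $\mathcal F'$, let $\mu_b(t)$ be the infimum of $\|w\|_m$ over all such solutions. It is finite because they have compact support. By (D1), we can choose such a solution $w_b(t,\cdot)$, definably in $(b,t)$, with
\[
\|w_b(t,\cdot)\|_m\leq\mu_b(t)+\varepsilon\min\{t,1\}.
\]
For all other $(b,t)$ put $w_b(t,\cdot):=0$. Define
\[
V_b^{e_1}(x):=p(x)+t^mw_b(t,y).
\]
In the same way, define $V_b^\sigma$ on the half-space $\sigma\cdot(x-c)>0$ for each $\sigma\in\{\pm e_1,\dots,\pm e_n\}$. Extend each $V_b^\sigma$ by zero.

\emph{Step 2: the family $\mathcal G$.}
For $z\neq0$ set
\[
\psi_\sigma(z):=\prod_{i=1}^n(2\sigma\cdot z-z_i)_+^{m+1}(2\sigma\cdot z+z_i)_+^{m+1},\qquad
\theta_\sigma:=\frac{\psi_\sigma}{\sum_{\sigma'}\psi_{\sigma'}}.
\]
The functions $\theta_\sigma$ form a semialgebraic $C^m$ partition of unity on $\R^n\setminus\{0\}$. They are homogeneous of degree zero, and $\sigma\cdot z\geq|z|/2$ on $\supp\theta_\sigma$. Let $\mathcal G$ consist of the maps
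\[
V_b(x):=\sum_\sigma\theta_\sigma(x-c)V_b^\sigma(x)\quad(x\neq c),\qquad V_b(c):=P(0).
\]
This family is definable, and it does not depend on $u$.

\emph{Step 3: estimates on one pyramid.}
Given $u$ and $c$, take $P:=J_cu$. Take $\varepsilon:=M$ if $M<\infty$, and $\varepsilon:=1$ otherwise. Put
\[
\omega(r):=\varepsilon\min\{r,1\}+\max_{|\alpha|=m}\ \sup_{x\in Q(c,r)}|\partial^\alpha u(x)-\partial^\alpha u(c)|.
\]
This function is finite and nondecreasing, tends to zero with $r$, and is at most $3M$. Taylor's formula gives
\begin{equation}\label{eq:taylor}
|\partial^\alpha(u-p)(x)|\lesssim\omega(|x-c|)\,|x-c|^{m-|\alpha|},\qquad|\alpha|\leq m.
\end{equation}
Fix a smooth function $\chi$ on $\R^{n-1}$ that equals $1$ near $Q(0,3)$ and vanishes for $|y|\geq4$. Since $u$ is a section of $H_a^{(m)}$, the map
\[
y\longmapsto\chi(y)\,t^{-m}(u-p)\big(c+(t,ty)\big)
\]
solves \eqref{eq:face}. By \eqref{eq:taylor}, its norm $\|\cdot\|_m$ is $\lesssim\omega(4t)$. It follows from $(\mathrm S_{n-1})$ that, for every $t>0$, the map $w_b(t,\cdot)$ solves \eqref{eq:face} and
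\begin{equation}\label{eq:wbound}
\|w_b(t,\cdot)\|_m\lesssim\omega(4t).
\end{equation}

Let $T^{e_1}$ be the union of the set $T_b$ from Lemma~\ref{lem:inverse} and the set $\{t>0:c_1+t\in T_a\}$, with $T_a$ from Lemma~\ref{lem:trace}. Its cardinality is bounded independently of $b$, by (D3). On the open set where $t>0$, $t\notin T^{e_1}$ and $|y|<3$, the map $V_b^{e_1}$ is $C^m$. There \eqref{eq:face} says that
\[
J_xV_b^{e_1}\in H_a^{(m)}(x)+\xi_1\mathcal P,\qquad V_b^{e_1}(x)\in K_a(x).
\]
By Lemma~\ref{lem:trace}, $V_b^{e_1}$ solves $\Gamma_a$ on this open set.

By the chain rule, $\partial_x^\alpha(t^mw_b(t,y))$ is a sum of terms
\[
t^{m-|\alpha|}\,q(y)\,t^j\partial_t^j\partial_y^\beta w_b(t,y),\qquad j+|\beta|\leq|\alpha|,
\]
with fixed polynomials $q$. We apply \eqref{eq:inverse} with $\rho=t/2$, followed by \eqref{eq:wbound}. If $[t/2,3t/2]\cap T^{e_1}=\emptyset$, this gives
\begin{equation}\label{eq:pyramid}
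|\partial^\alpha(V_b^{e_1}-p)(x)|\lesssim\omega(6t)\,t^{m-|\alpha|},\qquad|\alpha|\leq m.
\end{equation}
The same conclusions hold for every $\sigma$, with a finite set $T^\sigma$.

\emph{Step 4: conclusion.}
Put $v_c:=V_b$ and $T:=\bigcup_\sigma T^\sigma$. Let $Z_c$ be the set of all $j$ for which $(r_{j+1},r_j]$ meets $[s/2,4s]$ for some $s\in T$. Then $\#Z_c\leq4\,\#T$, which is bounded by some $N$ independent of $b$.

Let $x\in\Omega_c$ and $r:=|x-c|>0$. Then $[r/4,2r]\cap T=\emptyset$. If $x-c\in\supp\theta_\sigma$, the coordinates attached to $\sigma$ satisfy $r/2\leq t\leq r$ and $|y|\leq2$, so Step 3 applies. By Lemma~\ref{lem:pou}, $v_c$ solves $\Gamma_a$ at $x$. The product rule, \eqref{eq:pyramid} and \eqref{eq:taylor} give
\[
|\partial^\alpha(v_c-u)(x)|\lesssim\omega(6r)\,r^{m-|\alpha|},\qquad|\alpha|\leq m.
\]
The set $\Omega_c$ contains a neighborhood of $c$, we have $v_c(c)=u(c)$, and $\omega(6r)\to0$ as $r\to0$. Hence $v_c-u$ is $C^m$ near $c$, with zero jet at $c$. So $v_c$ solves $\Gamma_a$ at $c$ as well, and \eqref{eq:vc} follows from $\omega\leq3M$.
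\end{proof}

\begin{remark}
Each $\Omega_c$ contains a neighborhood of $c$ and a neighborhood of infinity. A finite cover therefore already gives a definable solution of each solvable $\Gamma_a$. It gives no bound on the number of pieces or on the norm, however, and both bounds are needed for the faces in dimension $n+1$.
\end{remark}

\subsection{Choice of the vertices}
Let $u$ be a solution of $\Gamma_a$ with $M=|u|_m>0$, and fix $v_c$ and $Z_c$ as in Lemma~\ref{lem:faces} for every $c$. For $X\subset\R^n$ and $r>0$, we say that $v$ \emph{fits $(X,r)$ with constant $B$} if it solves $\Gamma_a$ at every point of $X$ and
\[
|\partial^\alpha(v-u)(x)|\leq BMr^{m-|\alpha|}\qquad\forall~x\in X,\ |\alpha|\leq m.
\]

Fix semialgebraic $C^m$ functions $\zeta,\varphi_1,\dots,\varphi_L:\R^n\to[0,1]$ as follows. The function $\zeta$ equals $1$ on $Q(0,2)$ and is supported in $Q(0,3)$. The supports of the $\varphi_l$ have diameter at most $1/2$, and $\sum_l\varphi_l=1$ near $Q(0,3)$. For any function $f$ write $f^{c,\rho}(x):=f((x-c)/\rho)$.

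\begin{lemma}\label{lem:patch}
Suppose that $X\setminus Q(c,\rho)\subset\Omega_c$, and that $v'$ fits $(X\cap Q(c,3\rho),\rho)$ with constant $B$. Then
\[
v:=\zeta^{c,\rho}v'+(1-\zeta^{c,\rho})v_c
\]
solves $\Gamma_a$ at every $x\in X$, and
\[
|\partial^\alpha(v-u)(x)|\lesssim(1+B)M\max\{\rho,|x-c|\}^{m-|\alpha|}\qquad\forall~x\in X,\ |\alpha|\leq m.
\]
\end{lemma}
\begin{proof}
The first assertion follows from Lemma~\ref{lem:pou}. For the second, differentiate
\[
v-u=\zeta^{c,\rho}(v'-u)+(1-\zeta^{c,\rho})(v_c-u)
\]
and use \eqref{eq:vc}. The derivatives of $\zeta^{c,\rho}$ of order $i\geq1$ are $O(\rho^{-i})$ and are supported in $Q(c,3\rho)$.
\end{proof}

In the next lemma we choose the vertex whose construction reaches the smallest scale before it first fails. Every other vertex has then used up one of its exceptional scales, so this choice can be repeated at most $N$ times.

\begin{lemma}\label{lem:vertices}
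For each $k\geq0$ there are a definable family $\mathcal F_k$ and a constant $B_k$, both independent of $a$ and $u$, with the following property. If $X$ is compact, $\diam X\leq r_j$, and
\[
\#\big(Z_c\cap[j,\infty)\big)\leq k\qquad\forall~c\in X,
\]
then some member of $\mathcal F_k$ fits $(X,r_j)$ with constant $B_k$.
\end{lemma}
\begin{proof}
Let $\mathcal F_k$ consist of all maps $\zeta^{c,\rho}v'+(1-\zeta^{c,\rho})v''$, where $c\in\R^n$, $\rho>0$, $v''\in\mathcal G$, and either $v'\in\mathcal G$, or $k\geq1$ and
\begin{equation}\label{eq:inner}
v'=\sum_{l=1}^L\varphi_l^{c,\rho}g_l,\qquad g_1,\dots,g_L\in\mathcal F_{k-1}.
\end{equation}
Each $\mathcal F_k$ is a definable family. We prove the assertion by induction on $k$, and may assume $X\neq\emptyset$.

For $c\in X$ put
\[
\nu(c):=\min\big(Z_c\cap[j,\infty)\big),
\]
with $\min\emptyset:=\infty$ and $r_\infty:=0$. A point $x\in X$ with $|x-c|>r_{\nu(c)}$ lies in $\Sigma_i(c)$ for some $i$ with $j\leq i<\nu(c)$. Therefore
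\begin{equation}\label{eq:outer}
X\setminus Q(c,r_{\nu(c)})\subset\Omega_c.
\end{equation}
It suffices to find $c\in X$, a radius $\rho>0$ with $r_{\nu(c)}\leq\rho\leq r_j$, and a map $v'$ of one of the two permitted forms that fits $(X\cap Q(c,3\rho),\rho)$ with a controlled constant. Lemma~\ref{lem:patch} and \eqref{eq:outer} then give the required member of $\mathcal F_k$, since $\max\{\rho,|x-c|\}\leq r_j$ on $X$.

\emph{Case 1: $\sup_X\nu=\infty$.} This is always the case when $k=0$. By compactness there is a sequence $c_i\to c^*$ in $X$ with $\nu(c_i)\to\infty$; it may be constant if $\nu$ takes the value $\infty$. Choose $0<\rho\leq r_j$ with $Q(c^*,4\rho)\subset\Omega_{c^*}$. Then choose $c=c_i$ with $|c-c^*|\leq\rho$ and $r_{\nu(c)}\leq\rho$. We have $Q(c,3\rho)\subset Q(c^*,4\rho)$. By \eqref{eq:vc}, the map $v':=v_{c^*}$ fits $(X\cap Q(c,3\rho),\rho)$ with a constant $\lesssim1$, however small $\rho$ is.

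\emph{Case 2: $\sup_X\nu<\infty$.} Since $\nu$ takes integer values, it attains its maximum $i$ at some $c\in X$. Put $\rho:=r_i$. For every $c'\in X$, the set $Z_{c'}$ has an element in $[j,i]$, namely $\nu(c')$. Hence
\[
\#\big(Z_{c'}\cap[i+1,\infty)\big)\leq k-1\qquad\forall~c'\in X.
\]
The compact sets $X_l:=X\cap\supp\varphi_l^{c,\rho}$ have diameter at most $r_{i+1}$. By the induction hypothesis, some $g_l\in\mathcal F_{k-1}$ fits $(X_l,r_{i+1})$ with constant $B_{k-1}$. Define $v'$ by \eqref{eq:inner}. Near $Q(c,3\rho)$ we have $v'-u=\sum_l\varphi_l^{c,\rho}(g_l-u)$. By Lemma~\ref{lem:pou} and the product rule, $v'$ fits $(X\cap Q(c,3\rho),\rho)$ with a constant $\lesssim B_{k-1}$.
\end{proof}

\subsection{Existence and norm estimate}
We can now complete the recursion.

\begin{theorem}\label{thm:main}
Let $m,n,D\geq1$, and let $(\Gamma_a)_{a\in A}$ be a definable family of constraint systems on $\R^n$. There are a definable family $\mathcal F$ and a constant $C$ such that, whenever $\Gamma_a$ has a solution $u\in C^m(\R^n;\R^D)$, it has a solution $v\in\mathcal F$ with
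\[
|v|_0\leq|u|_0,\qquad|v|_m\leq C|u|_m.
\]
In particular, every definable constraint system that has a $C^m$ solution has a definable $C^m$ solution.
\end{theorem}
\begin{proof}
Since $(\mathrm S_0)$ holds, it remains to deduce $(\mathrm S_n)$ from $(\mathrm S_{n-1})$. Enlarge the given family by the systems $(H_a,K_a\cap[-\lambda,\lambda]^D)$ with $\lambda\geq0$. If $u$ is bounded, it solves the system with $\lambda=|u|_0$, and every solution $v$ of that system satisfies $|v|_0\leq|u|_0$. It is therefore enough to obtain the second estimate, for an arbitrary definable family.

Let $\mathcal F$ consist of the polynomial maps of degree less than $m$, together with all maps
\[
\zeta^{0,\rho}v'+(1-\zeta^{0,\rho})v'',\qquad\rho>0,\quad v'\in\mathcal F_N,\quad v''\in\mathcal G.
\]
If $|u|_m=0$, take $v=u$. Otherwise let $M=|u|_m$, and choose $\rho=r_j$ so large that $\R^n\setminus Q(0,\rho)\subset\Omega_0$. The cube $Q(0,3\rho)$ has diameter at most $r_{j-3}=8\rho$. By Lemma~\ref{lem:vertices} with $k=N$, some $v'\in\mathcal F_N$ fits $(Q(0,3\rho),\rho)$ with constant $8^mB_N$.

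Lemma~\ref{lem:patch}, with $X=\R^n$ and $c=0$, now gives a solution $v\in\mathcal F$. Its estimate for $|\alpha|=m$ reads $|v-u|_m\lesssim M$, and hence $|v|_m\lesssim|u|_m$.
\end{proof}

\begin{remark}
The vertices and radii above may depend on $u$ in a non-definable way. This does no harm, since they are only boundedly many real parameters of $\mathcal F$. Besides these parameters and the numbers $|u|_0$ and $|u|_m$, the map $v$ uses only the jets of $u$ at the vertices.

By (D1), the theorem also shows that $A_0:=\{a:\Gamma_a\text{ is solvable}\}$ is definable, and that solutions can be chosen definably in $a\in A_0$. In the semialgebraic case, the number and the degrees of the polynomials describing $v$, as well as the constant $C$, are thus bounded in terms of $m$, $n$, $D$ and the number and degrees of the polynomials describing $\Gamma$.
\end{remark}

\section{Extensions, equations and selections}\label{sec:appl}

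\subsection{Whitney extension and linear equations}
We begin with the three questions from the introduction.

\begin{corollary}\label{cor:three}
Let $m,n\geq1$.
\begin{enumerate}
\item If a definable function $f:E\to\R$, with $E\subset\R^n$, has a $C^m$ extension to $\R^n$, then it has a definable one. The same holds for nonnegative extensions.
\item Let $A_1,A_2$ be definable matrix-valued functions on $\R^n$, and let $f_1,f_2$ be definable vector-valued functions. If the system
\[
A_1(x)u(x)=f_1(x),\qquad A_2(x)u(x)\leq f_2(x)
\]
has a $C^m$ solution, then it has a definable $C^m$ solution.
\item A definable bundle that has a $C^m$ section has a definable $C^m$ section.
\end{enumerate}
In each case, if the given solution has bounded derivatives up to order $m$, the definable solution can be chosen with the same property.
\end{corollary}
\begin{proof}
For (1) and (2) take $H(x)=\mathcal P$. In (1), let $K(x)=\{f(x)\}$ on $E$, and let $K(x)$ be $\R$ or $[0,\infty)$ elsewhere. In (2), let $K(x)$ be the set of solutions of the system at $x$. For (3) take $K(x)=\R^D$. Then apply Theorem~\ref{thm:main} and \eqref{eq:interp}.
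\end{proof}

\subsection{Approximation by definable sections}
We use Whitney's spectral theorem in the following form \cite[Chapter II, \S1]{Mal66}. Let $Q$ be a closed cube and $\mathcal M$ a $C^m(Q)$-submodule of $C^m(Q;\R^D)$. If, at every point of $Q$, the map $g\in C^m(Q;\R^D)$ has the same $m$-jet as some element of $\mathcal M$, then $g$ lies in the closure of $\mathcal M$.

\begin{corollary}
Every section $u$ of a definable bundle $H$ is a limit of definable sections, in the topology of $C^m$ convergence on compact sets.
\end{corollary}
\begin{proof}
For $c\in\R^n$, replace $H(c)$ by $\{J_cu\}$. The result is a definable bundle with the section $u$. Thus $H$ has a definable section $g_c$ with $J_cg_c=J_cu$.

Fix a closed cube $Q$, and let $\mathcal M$ be generated by the maps $g_c-g_0$ with $c\in Q$. By the spectral theorem, $u-g_0$ is a limit in $C^m(Q;\R^D)$ of finite sums $\sum_i\phi_i(g_{c_i}-g_0)$. Polynomials are dense in $C^m(Q)$, so the $\phi_i$ may be taken to be polynomials. Then $g_0+\sum_i\phi_i(g_{c_i}-g_0)$ is definable, and it is a section on all of $\R^n$ by \eqref{eq:coset}.
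\end{proof}

\subsection{Lipschitz and $C^{m-1,1}$ selections}
The uniformity in Theorem~\ref{thm:main} allows us to pass to limits. Let $C^{m-1,1}$ consist of the $C^{m-1}$ maps on $\R^n$ whose derivatives of order $m-1$ are Lipschitz. For these maps, $|\cdot|_m$ is understood as an essential supremum.

\begin{corollary}
Let $K(x)\subset\R^D$, $x\in\R^n$, be a definable family of closed convex sets. If some $u\in C^{m-1,1}$ satisfies $u(x)\in K(x)$ for all $x$, then so does some definable $v\in C^{m-1,1}$ with $|v|_m\leq C|u|_m$. The constant $C$ does not depend on $u$.

In particular, a definable map with closed convex values on a set $E\subset\R^n$ has a definable Lipschitz selection whenever it has a Lipschitz selection.
\end{corollary}
\begin{proof}
For $0<\delta<1$ and $\lambda>0$, let $K_{\delta,\lambda}(x)$ be the set of all $z\in\R^D$ such that
\[
\dist(z,K(x))\leq\delta\ \text{ if }|x|\leq1/\delta,\qquad|z|\leq\lambda\ \text{ if }|x|\leq1.
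\]
These sets are convex. Apply Theorem~\ref{thm:main} to the family $(\mathcal P,K_{\delta,\lambda})$, and then fix $\lambda:=1+\sup_{Q(0,1)}|u|$. For each $\delta$, a sufficiently fine mollification of $u$ is a solution, and its seminorm is at most $|u|_m$. By the theorem and (D1), there are solutions $v_\delta$, definable in $\delta$, with $|v_\delta|_m\leq C|u|_m$.

Since $|v_\delta|\leq\lambda$ on $Q(0,1)$, Taylor's formula shows that the $v_\delta$ are bounded in $C^m$ on every cube. The pointwise limit $v:=\lim_{\delta\to0}v_\delta$ therefore exists by (D2), and it is definable. By the Arzel\`a--Ascoli theorem, the convergence holds in $C^{m-1}$ on every cube. Hence $v\in C^{m-1,1}$ and $|v|_m\leq C|u|_m$. Finally $v(x)\in K(x)$, because $K(x)$ is closed.

For the last assertion take $m=1$, put $K(x)=\R^D$ outside $E$, and extend each component of the given selection to a Lipschitz function on $\R^n$.
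\end{proof}

\begin{remark}
Neither the module condition nor the finiteness of $m$ can be omitted. The equation $u'(x)=1/(1+x^2)$ is an affine semialgebraic condition on $1$-jets, and it has no semialgebraic solution. The function equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$ has a $C^\infty$ extension but no semialgebraic one, since semialgebraic $C^\infty$ functions are analytic.

Our proof does not show that the constant in Theorem~\ref{thm:main} can be chosen to depend on $m$, $n$ and $D$ alone.
\end{remark}

\end{document}
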